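\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Logconcave Sampling with Polylogarithmic Dependence on Smoothness: $n^{3/2}$ Gradients Suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider sampling from a logconcave distribution $\nu\propto e^{-f}$ on $\R^n$ when $f$ is smooth but arbitrarily ill-conditioned.
We show that $\tilde O(n^{3/2})$ evaluations of $f$ and $\nabla f$ suffice, as do $\tilde O(n^{5/2})$ evaluations of $f$ alone.
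No warm start or rounding is assumed.
The Lipschitz constants of the gradient and Hessian, the spread of $\nu$, and the accuracy enter only through logarithms.
The best earlier bound with such a dependence is $\tilde O(n^3)$ evaluations.
The main step is a preconditioner that is learned from polylogarithmically many samples.
As a consequence, for a non-logconcave target satisfying a log-Sobolev inequality, the only smoothness parameter that enters polynomially is the negative curvature of $f$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\newpage

\section{Introduction}

Convex optimization has two kinds of first-order algorithms.
Gradient methods are nearly insensitive to the dimension $n$, but their cost is polynomial in the condition number $\kappa$.
Cutting-plane methods use $\tilde O(n)$ gradients, and their cost is logarithmic in $\kappa$~\cite{Vai96}.

For sampling from $\nu\propto e^{-f}$, the first kind is now well developed.
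Vempala and Wibisono~\cite{VW19} showed that the Unadjusted Langevin Algorithm converges in a number of steps polynomial in $n$ and $\kappa=L/\alpha$, where $L$ bounds the Hessian of $f$ and $\alpha$ is the log-Sobolev constant of $\nu$.
Recent algorithms bring the dependence on $n$ down to $n^{o(1)}$~\cite{OAI26,Guo26}, or reach $\tilde O(\sqrt\kappa\,n^{1/4})$ queries for strongly logconcave targets from a warm start~\cite{CCLZ26}.
All of these bounds are polynomial in $\kappa$.
The discussion in~\cite{VW19} asks whether affine invariance could lead to a sampler that depends only logarithmically on the smoothness parameters.

The known samplers with logarithmic dependence come from the theory of convex bodies.
They first put $\nu$ in near-isotropic position and then run a random walk.
The cost of the first step has fallen from $\tilde O(n^4)$ evaluations of $f$~\cite{LV06} to $\tilde O(n^{3.5})$~\cite{JLLV26,KV25}, and recently to $\tilde O(n^3)$ in the work of Liu, Peng, Stepin and Tang~\cite{LPST26}.
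The last paper also proves that isotropic rounding of a convex body requires $\tilde\Omega(n^3)$ membership queries.
This route has an evident bottleneck even when gradients are available.
An empirical covariance matrix needs $n$ samples, so at $n$ gradients per sample it costs $n^2$ gradients.

We give an algorithm that avoids this bottleneck.
A \emph{query} at $x$ returns $f(x)$ and $\nabla f(x)$.
As usual in oracle complexity, queries and arithmetic are exact over the reals.
Following~\cite{VW19}, we call $f$ {\bf $(L,M)$-smooth} if $\|\nabla^2f\|_\op\le L$ everywhere and $\nabla^2 f$ is $M$-Lipschitz.
Throughout, $n\ge2$, and $C,c>0$ denote absolute constants.

\begin{theorem}\label{Thm:Main}
Let $f$ be convex and $(L,M)$-smooth, and let $\nu\propto e^{-f}$ satisfy $\E_\nu|x|^2\le R^2$.
Given $L,M,R$ and $0<\eps\le\frac12$, one can generate a point whose law is within total variation distance $\eps$ of $\nu$ using in expectation
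\[
O\big(n^{3/2}\log^C\Xi\big)\ \text{ queries},\qquad\text{where }\ \Xi=\frac{n+LR^2+MR^3}{\eps}.
\]
If only values of $f$ are available, then $O(n^{5/2}\log^C\Xi)$ evaluations suffice.
\end{theorem}

An affine change of variables alters this bound only through the logarithm.
For example, if $f$ is strongly convex and its parameters are at most $e^{\mathrm{polylog}(n)}$, then the cost is $n^{3/2}\,\mathrm{polylog}(n/\eps)$.
The bound for evaluations improves on the $\tilde O(n^3)$ of~\cite{LPST26} for smooth targets.
It has the same exponent as the cold-start bound of Kook and Vempala~\cite{KV26} for targets that are already near-isotropic.
Those two results, unlike ours, need no smoothness.
In the other direction, $\Omega(n)$ queries are necessary even for Gaussians~\cite{CDLLN23}, and we do not close the remaining gap of $\sqrt n$.

The heart of the proof is a way to precondition from very few samples (Theorem~\ref{Thm:Round} in Section~\ref{Sec:Precond}).
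It finds coordinates in which the level set $\{f\le\min f+n\}$ contains a ball of radius $\tilde\Omega(1)$, while $\nu$ has second moment $\tilde O(n)$.
It uses $\tilde O(n)$ queries and polylogarithmically many samples from regularized versions of $\nu$.
So few samples span almost none of $\R^n$.
We use them mainly to choose the points at which we differentiate a proximal map.
Each Jacobian of this map is a full $n\times n$ matrix with norm at most $1$, and it costs only $\tilde O(n)$ queries.
We show that the average Jacobian is large enough in the directions where $\nu$ is long, and small enough that rescaling by it preserves the inner ball.

The samples themselves come from a billiard in the epigraph of the potential, which costs $\tilde O(n^{3/2})$ queries per sample in these coordinates (Theorem~\ref{Thm:Billiard} in Section~\ref{Sec:Billiard}).
This part adapts recent work on accelerated entropy decay~\cite{Lu26,MSWW26}.

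Theorem~\ref{Thm:Main} also has a consequence in the non-logconcave setting of~\cite{VW19}.
Below, $H_\nu(\rho)$ denotes the Kullback-Leibler (KL) divergence of $\rho$ from $\nu$.

\begin{theorem}\label{Thm:LSI}
Let $f$ be $(L,M)$-smooth with $\nabla^2f\succeq-\gamma I$, where $0\le\gamma\le L$.
Let $\nu\propto e^{-f}$ satisfy the log-Sobolev inequality with constant $\alpha>0$.
Given a sample from any $\rho_0$ with $H_\nu(\rho_0)\le H_0$, one can sample from $\nu$ to total variation error $\eps$ using in expectation
\[
\tilde O\Big(\Big(1+\frac\gamma\alpha\Big)\,n^{3/2}\Big)
\]
queries. The hidden factor is polylogarithmic in $n$, $L/\alpha$, $M/\alpha^{3/2}$, $H_0$ and $1/\eps$.
\end{theorem}

Zhou and Suzuki~\cite{ZS26} proved that $L$-smooth log-Sobolev targets require $\Omega(L/\alpha)$ queries in general, already in polylogarithmic dimension.
Theorem~\ref{Thm:LSI} shows that when the Hessian is Lipschitz, large positive curvature cannot be the cause of such a bound.

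Section~\ref{Sec:Review} collects the known results that we use.
Section~\ref{Sec:Precond} describes the preconditioner and Section~\ref{Sec:Billiard} the billiard.
The proofs are in Section~\ref{Sec:Proofs}, and Section~\ref{Sec:Disc} lists what remains open.

\section{Review of logconcave distributions}
\label{Sec:Review}

We write $|u|$ for the Euclidean norm and $|u|_A=\ip{u}{Au}^{1/2}$ for $A\succeq0$.
The letter $G$ denotes a standard Gaussian vector in $\R^n$, independent of the other variables.

\subsection{KL divergence and isoperimetry}

The {\bf KL divergence} is $H_\nu(\rho)=\int\rho\log\frac\rho\nu$.
A distribution $\nu$ satisfies the {\bf log-Sobolev inequality (LSI)} with constant $\alpha$ if $H_\nu(\rho)\le\frac1{2\alpha}\E_\rho|\nabla\log\frac\rho\nu|^2$ for all $\rho$.
LSI implies {\bf Talagrand's inequality} $W_2(\rho,\nu)^2\le\frac2\alpha H_\nu(\rho)$~\cite{OV00}.

We need three facts about logconcave distributions.

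First, Gaussian concentration implies LSI~\cite{Mil10}.
If $\nu$ is logconcave and $\nu(|g-\E_\nu g|\ge s)\le2e^{-s^2/b^2}$ for all $1$-Lipschitz $g$ and all $s>0$, then $\nu$ satisfies LSI with constant $c/b^2$.

Second, KL divergence from a logconcave $\nu$ is {\bf displacement convex}~\cite{McC97}.
In particular, if $(X,V)$ is the $W_2$-optimal coupling of $\rho$ and $\nu$, and $\rho_t$ is the law of $(1-t)X+tV$, then
\begin{equation}\label{Eq:McCann}
H_\nu(\rho_t)\le H_\nu(\rho)\qquad\text{for }0\le t\le1.
\end{equation}

Third, by Klartag's theorem~\cite{Kla23}, every logconcave $\rho$ on $\R^n$ with covariance $\Sigma$ satisfies the {\bf Poincar\'e inequality}
\begin{equation}\label{Eq:KLS}
\Var_\rho(g)\le\frac1\beta\,\E_\rho|\nabla g|_\Sigma^2,\qquad \beta:=\frac{c}{\log n}\le1 .
\end{equation}
It follows that $\E_\rho\, e^{\sqrt\beta(g-\E_\rho g)}\le3$ whenever $g$ is $1$-Lipschitz for $|\cdot|_{\Sigma^{-1}}$~\cite{BL97}.
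By the variational formula for KL divergence and Kantorovich duality, any $Z\sim\mu$ can therefore be coupled with $X'\sim\rho$ so that
\begin{equation}\label{Eq:W1}
\E|Z-X'|_{\Sigma^{-1}}\le\beta^{-1/2}\big(H_\rho(\mu)+\log3\big).
\end{equation}

\subsection{Moments and norms}

\begin{lemma}\label{Lem:Moments}
Let $F$ be strongly convex with bounded Hessian and $\min F=F(0)=0$, and let $X$ have density proportional to $e^{-F}$. Then
\[
\E F(X)\le\E\ip{X}{\nabla F(X)}=n,\qquad \E F(X)^2\le n^2+n,\qquad \E e^{F(X)/2}\le2^n .
\]
\end{lemma}

The short proof is in Section~\ref{Pf:Review}.

Let $\|\cdot\|$ be any norm on $\R^n$.
{\bf Borell's lemma}~\cite{Bor74} gives an absolute constant $C_0\ge1$ such that every logconcave $X$ satisfies
\begin{equation}\label{Eq:Borell}
(\E\|X\|^2)^{1/2}\le C_0\,\E\|X\|,\qquad \Pr\big(\|X\|\ge C_0s\,\E\|X\|\big)\le e^{-s}\quad(s\ge1).
\end{equation}
{\bf Pisier's inequality}~\cite[Chapter 2]{Pis89} controls the linear part of a function of a Gaussian vector.
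If $\Phi\colon\R^n\to\R^n$ and $D=\E[\Phi(G)G^\top]$, then
\begin{equation}\label{Eq:Pisier}
\E\|DG\|\le C\log n\,\big(\E\|\Phi(G)\|^2\big)^{1/2}.
\end{equation}
We also use the bound $\E\|AG\|\le\|A\|_\op\,\E\|G\|$ for $n\times n$ matrices $A$.
It holds because a contraction is a convex combination of orthogonal matrices.

\subsection{Two algorithmic tools}
\label{Sec:Tools}

{\bf Cutting planes.}
Suppose a function on $\R^n$ has Hessian between $\alpha I$ and $LI$, and its minimizer lies in a known ball of radius $b$.
Then the minimizer can be located to within $\zeta\le b$ using $O(n\log\frac{nLb}{\alpha\zeta})$ queries~\cite{Vai96}.

{\bf Rejection.}
Suppose $\pi'\propto e^{-g}\pi$ with $g\ge0$.
Draw from $\pi'$ and accept with probability $\min\{1,e^{g-1}\}$, which is at least $1/e$.
The accepted law is proportional to $w\pi$, where $w=\min\{1,e^{1-g}\}$.
Reweighting by any $0\le w\le1$ moves $\pi$ by at most $1-\E_\pi w$ in total variation, so the accepted law is within $\pi(g>1)$ of $\pi$.
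An error $\delta$ in the law of the draws adds $O(\delta)$.

\section{Preconditioning from few samples}
\label{Sec:Precond}

Section~\ref{Pf:Main} reduces Theorem~\ref{Thm:Main} to the following normal form, with $\kappa=O(\Xi)$.

\begin{assumption}\label{As:Normal}
We have $f(0)=0$, $\nabla f(0)=0$ and $\kappa^{-1}I\preceq\nabla^2f\preceq I$, and $\nabla^2f$ is $\kappa$-Lipschitz.
\end{assumption}

With $\beta$ from~\eqref{Eq:KLS} and $C_0$ from~\eqref{Eq:Borell}, we fix the parameters
\begin{equation}\label{Eq:Params}
\Lambda=88\,C_0,\qquad q=\big\lceil\beta^{-1}\log(\Lambda^2n)\big\rceil=O(\log^2n),\qquad \sigma=\Lambda q\sqrt n .
\end{equation}
A {\bf preconditioner} is a matrix $P\succ0$.
Its {\bf regularized potential} and its {\bf radius} are
\[
F_P(x)=f(x)+\frac{|x|_{P^{-1}}^2}{2\sigma^2},\qquad R(P)=\big(\E_\nu|x|^2_{P^{-1}}\big)^{1/2}.
\]
By \emph{$P$-coordinates} we mean the change of variables $x\mapsto P^{-1/2}x$, which turns $P$ into $I$.
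We want to increase $P$ until $R(P)\le\sigma$, while the set $\{F_P\le n\}$ keeps a large inner ball in $P$-coordinates.

\subsection{One round of the algorithm}

We describe a round in $P$-coordinates, and write $F=F_P$ and $\rho\propto e^{-F}$.
Define the {\bf symmetrization} of $F$ and its {\bf Moreau envelope} by
\[
\hat F(z)=\min_{x-x'=z}\{F(x)+F(x')\},\qquad
\Psi(y)=\min_z\Big\{\hat F(z)+\frac12|y-z|^2\Big\}.
\]
Both are even, convex and nonnegative, and $\Psi\le\hat F\le F$.
The minimizer $z=\Pi(y)=y-\nabla\Psi(y)$ is the {\bf proximal map}.

Let $(x,x')$ minimize $F(x)+F(x')+\frac12|y-x+x'|^2$.
The optimality conditions are $\nabla\Psi(y)=y-x+x'=\nabla F(x)=-\nabla F(x')$.
Differentiating them in $y$ gives
\begin{equation}\label{Eq:Jac}
\nabla^2\Psi(y)=\big(I+\nabla^2F(x)^{-1}+\nabla^2F(x')^{-1}\big)^{-1}.
\end{equation}
So $\nabla\Pi(y)=I-\nabla^2\Psi(y)$ lies between $0$ and $I$, and it is determined by one convex minimization and two Hessians.

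We evaluate this Jacobian at the random {\bf probe}
\begin{equation}\label{Eq:Probe}
Y=G+\frac1{2q}\sum_{i=1}^qX_i,\qquad X_1,\dots,X_q\sim\rho\ \text{ independent}.
\end{equation}
Let $D=\E\,\nabla\Pi(Y)$ and $B=I-D=\E\,\nabla^2\Psi(Y)$.
A round has two steps.
\begin{enumerate}
\item Average $\nabla\Pi(Y)$ over independent probes to obtain a symmetric estimate $\hat D$ of $D$.
\item Draw one more sample $X_0\sim\rho$, and set
\begin{equation}\label{Eq:Update}
P'=I+\Lambda^2\hat D^2+X_0X_0^\top .
\end{equation}
\end{enumerate}
In the original coordinates the new preconditioner is $P^{1/2}P'P^{1/2}$.
The round commutes with linear changes of variables.

\begin{example}
If $F(x)=\frac12\ip{x}{Ax}$, then $D=(I+A/2)^{-1}$.
In a direction where $\rho$ has large variance, $D\approx1$, and the term $\Lambda^2D^2$ multiplies the preconditioner by about $1+\Lambda^2$.
In a direction where $\rho$ has small variance, this term is negligible.
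\end{example}

\subsection{The inner ball is preserved}

Let $\|\cdot\|_F$ be the norm with unit ball $\{\hat F\le n\}$.
Since $\hat F$ is convex and vanishes at $0$,
\begin{equation}\label{Eq:Norm}
\|z\|_F\le1+\hat F(z)/n .
\end{equation}
We track the quantity $\ell(P)=\E\|P^{1/2}G\|_{F_P}$, which equals $\E\|G\|_F$ in $P$-coordinates.
It certifies an inner ball, although it does not tell us where the ball is.

\begin{lemma}\label{Lem:Ball}
In $P$-coordinates, the set $\{F\le n\}$ contains a ball of radius $1/(3\ell(P))$.
\end{lemma}

A round can multiply the preconditioner by a large constant, yet it increases $\ell$ essentially additively.
The reason is that $\Pi(Y)$ typically has bounded norm $\|\cdot\|_F$, and Pisier's inequality passes this bound to its linear part.

\begin{lemma}\label{Lem:Inner}
We have $\ \ell(P')\le\big(1+\Lambda\|\hat D-D\|_\op\big)\,\ell(P)+C\log n+F(X_0)/n$.
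\end{lemma}

These two lemmas are proved in Section~\ref{Pf:Inner}.

\subsection{The radius contracts}

For a random vector $W$ with smooth positive density $p$, the {\bf score} is $s_W=-\nabla\log p(W)$ and the {\bf Fisher information matrix} is $\J(W)=\E[s_Ws_W^\top]$.
Let $\Sigma$ be the covariance of $\rho$.
The Fisher information of a single sample can be far larger than $\Sigma^{-1}$.
The averaging in~\eqref{Eq:Probe} repairs this.

\begin{lemma}\label{Lem:Fisher}
The probe satisfies $\J(Y)\preceq8q^2\,\Sigma^{-1}$.
\end{lemma}

The proof uses the construction of Stein kernels by Courtade, Fathi and Pananjady~\cite{CFP19}.
For related results on Fisher information of sums under a Poincar\'e inequality, see~\cite{ABBN04,JB04,CS26}.

By Lemma~\ref{Lem:Fisher}, the probe is spread smoothly along every long direction of $\rho$.
The convex function $\Psi$ is only $O(n)$ on the probe, so its average curvature along such directions must be small.

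\begin{lemma}\label{Lem:Flat}
For $X\sim\rho$ and every $u\in\R^n$,
\begin{align}
\E|B(X-\E X)|^2&\le24\,q^2n,\label{Eq:Flat1}\\
|Bu|^2&\le17\,qn\,\|u\|_F\,|u|_{\Sigma^{-1}}.\label{Eq:Flat2}
\end{align}
\end{lemma}

The target $\nu$ may lie far outside the region where $\rho$ is concentrated.
Because~\eqref{Eq:Flat2} is only linear in $|u|_{\Sigma^{-1}}$, we can still carry the conclusion from $\rho$ to $\nu$.

\begin{lemma}\label{Lem:Contract}
Let $\mathcal E$ be the event $\|\hat D-D\|_\op\le1/\Lambda$.
If $R(P)\ge\sigma$, then $\E[R(P')\mathbf 1_{\mathcal E}]\le\frac12R(P)$.
\end{lemma}

Lemmas~\ref{Lem:Fisher}--\ref{Lem:Contract} are proved in Sections~\ref{Pf:Fisher}--\ref{Pf:Contract}.

\subsection{Guarantee for the preconditioner}

\begin{theorem}\label{Thm:Round}
Let Assumption~\ref{As:Normal} hold, let $0<\delta\le\frac12$, and set $T=\lceil\log_2(3\sqrt{n\kappa}/\delta)\rceil$ and $r=c/T^2$.
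Starting from $P_0=I$, one can carry out $T$ rounds with $O(T^6)$ samples from the distributions $\rho_j\propto e^{-F_{P_j}}$ and an expected $O(nT^5)$ queries, so that with probability at least $1-\delta$:
\begin{enumerate}
\item for each $j\le T$, the set $\{F_{P_j}\le n\}$ contains a ball of radius $r$ in $P_j$-coordinates;
\item $R(P_T)\le\sigma=O(\sqrt n\log^2n)$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{Pf:Round}.
It remains to supply the samples.

\section{Billiard dynamics}
\label{Sec:Billiard}

In this section $F$, $\sigma$ and $L$ are arbitrary, subject to the hypotheses of the following theorem.

\begin{theorem}\label{Thm:Billiard}
Let $F$ be $C^2$ with $\min F=F(0)=0$ and $\sigma^{-2}I\preceq\nabla^2F\preceq LI$, where $\sigma,L\ge1$.
Suppose $\{F\le n\}$ contains a unit ball, whose center need not be known.
For $0<\delta\le\frac12$, one can sample from $\rho\propto e^{-F}$ to total variation error $\delta$ using an expected $O(n\sigma\log^C(nL\sigma/\delta))$ queries.
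\end{theorem}

The ingredients have several precedents.
The lift to the epigraph follows Kook and Vempala~\cite{KV25}, and the billiard walk is due to Gryazina and Polyak~\cite{GP14}.
Eberle and L\"orler~\cite{EL24} proved accelerated $L^2$ convergence for reflected Hamiltonian dynamics, and~\cite{LPST26} gives an accelerated warm-start sampler for convex bodies.
For dynamics without walls, accelerated convergence in KL divergence is due to Lu~\cite{Lu26} and to Mitra, Srinivasan, Wang and Wibisono~\cite{MSWW26}.
Since we need walls and a count of collisions from a cold start, we give a full proof.

\subsection{The dynamics}

Let $N=2n+2+2\log(1/\delta)$. For $z=(x,h)\in\R^{n+1}$, define
\[
\Omega=\{(x,h):Nh>F(x)\},\qquad U(z)=Nh+\tfrac12h^2,\qquad \mu\propto e^{-U}\mathbf 1_\Omega .
\]
The set $\Omega$ and the function $U$ are convex.
Without the term $h^2/2$, the $x$-marginal of $\mu$ would be exactly $\rho$.
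That term gives $\mu$ Gaussian tails, and we remove it at the end by rejection.

\begin{lemma}\label{Lem:Lift}
The distribution $\mu$ satisfies LSI with constant $\lambda^2$, where $\lambda=c/\sigma$.
\end{lemma}

Inside $\Omega$ a particle moves by $\dot z=v$, $\dot v=-\nabla U(z)$.
This flow is explicit and does not involve $F$.
When the particle hits $\partial\Omega$ at a point with inward unit normal $e$, the component $\ip ve$ is replaced by an independent {\bf Rayleigh variable} $\xi$, with density $\xi e^{-\xi^2/2}$ on $(0,\infty)$.
The tangential component is unchanged.
This is the thermal wall of kinetic theory.
Unlike specular reflection, it gives each collision an impulse of at least constant expected size, which lets us count collisions.

\begin{lemma}\label{Lem:Invariant}
Almost surely, there are finitely many collisions in any bounded time interval.
The distribution $\Gamma=\mu\otimes\N(0,I_{n+1})$ is stationary for $(z_t,v_t)$.
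\end{lemma}

One step of the {\bf billiard chain} from $z_0$ draws $v_0\sim\N(0,I_{n+1})$ and an exponential time $\tau$ of rate $\lambda$, independently, and returns $z_\tau$.

\subsection{Convergence of KL divergence and cost of a step}

\begin{lemma}\label{Lem:KL}
Suppose $z_0\sim\mu_0$, where $\mu_0\le A\mu$ for some $A<\infty$. Then the law $\mu_+$ of $z_\tau$ satisfies $\mu_+\le A\mu$ and
\[
H_\mu(\mu_+)\le\tfrac89\,H_\mu(\mu_0).
\]
\end{lemma}

As in~\cite{Lu26}, the proof pairs the velocity with an optimal transport displacement.
We transport in space and time jointly, a device we take from Serre's work on gas dynamics~\cite{Ser18}.
This avoids differentiating a transport map with respect to the evolving law.

\begin{lemma}\label{Lem:Collisions}
Under the same hypothesis, the expected number of collisions in one step is $O(\sigma(N+\log A))$.
\end{lemma}

These four lemmas and Theorem~\ref{Thm:Billiard} are proved in Section~\ref{Pf:Billiard}.

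\section{Proofs and details}
\label{Sec:Proofs}

\subsection{Proofs for \S\ref{Sec:Review}: Logconcave distributions}
\label{Pf:Review}

\begin{proof}[Proof of Lemma~\ref{Lem:Moments}]
Convexity gives $0\le F(x)\le\ip{x}{\nabla F(x)}$.
Integration by parts gives $\E\ip X{\nabla F}=n$ and $\E[F\ip X{\nabla F}]=n\,\E F+n$.
This proves the first two claims.
The third follows from $F(x)/2\ge F(x/2)$ and a change of variables.
\end{proof}

\subsection{Proofs for \S\ref{Sec:Precond}: Preconditioning}

We begin with a bound on $\Psi$ at the probe.
Take $z=\frac1q\sum_iX_i$ in the definition of $\Psi(2Y)$. Since $\hat F\le F$ and $F$ is convex,
\[
\Psi(2Y)\le2|G|^2+\frac1q\sum_{i=1}^qF(X_i).
\]
Lemma~\ref{Lem:Moments} and the convexity of $\Psi$ then give
\begin{equation}\label{Eq:PsiBound}
\E\,\Psi(2Y)\le3n,\qquad\big(\E\,\Psi(2Y)^2\big)^{1/2}\le5n,\qquad \Psi(Y)\le\tfrac12\Psi(2Y).
\end{equation}

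\subsubsection{Proofs of Lemmas~\ref{Lem:Ball} and~\ref{Lem:Inner}}
\label{Pf:Inner}

\begin{proof}[Proof of Lemma~\ref{Lem:Ball}]
Take a largest ball in $K=\{F\le n\}$, with center $x_*$ and radius $r$.
The outer unit normals at its points of contact with $\partial K$ have $0$ in their convex hull.
Otherwise a small shift would move the ball off the boundary.
So there is a random unit vector $\theta$ with $\E\theta=0$ and $\ip\theta{x-x_*}\le r$ for all $x\in K$.

If $\|z\|_F\le1$, then $z=x-x'$ with $x,x'\in K$, and
\[
|\ip\theta z|\le\big(r-\ip\theta{x-x_*}\big)+\big(r-\ip\theta{x'-x_*}\big).
\]
The right side has mean $2r$. By homogeneity, $\E_\theta|\ip\theta z|\le2r\|z\|_F$ for every $z$.
Averaging over $z=G$ gives $\sqrt{2/\pi}\le2r\,\ell(P)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem:Inner}]
Let $\Phi(G)=\E[\Pi(Y)\mid G]$.
Gaussian integration by parts gives $\E[\Phi(G)G^\top]=D$.
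Since $\hat F(\Pi(y))\le\Psi(y)$, the bounds~\eqref{Eq:Norm} and~\eqref{Eq:PsiBound} give
\[
\big(\E\|\Phi(G)\|_F^2\big)^{1/2}\le\big(\E\|\Pi(Y)\|_F^2\big)^{1/2}\le4 .
\]
Hence $\E\|DG\|_F\le C\log n$ by~\eqref{Eq:Pisier}.

Since $P'\succeq I$, we have $F_{P'}\le F$, and so $\|\cdot\|_{F_{P'}}\le\|\cdot\|_F$.
A Gaussian vector with covariance $P'$ can be written as $G+\Lambda\hat DG'+gX_0$, where $G$, $G'$ and the scalar $g$ are independent standard Gaussians.
Therefore
\[
\ell(P')\le\ell(P)+\Lambda\,\E\|DG\|_F+\Lambda\|\hat D-D\|_\op\,\ell(P)+\|X_0\|_F .
\]
Finally, $\|X_0\|_F\le1+F(X_0)/n$ by~\eqref{Eq:Norm}, and $\Lambda$ is an absolute constant.
\end{proof}

\subsubsection{Proof of Lemma~\ref{Lem:Fisher}}
\label{Pf:Fisher}

\begin{proof}
Let $X\sim\rho$, and let $W$ be independent of $X$ with a smooth positive density. We claim that
\begin{equation}\label{Eq:FisherStep}
\J(W)\preceq a\,\Sigma^{-1}\quad\Longrightarrow\quad\J(X+W)\preceq\big(\beta^2+(1-\beta)a\big)\Sigma^{-1}.
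\end{equation}
The claim is affine invariant, so to prove it we may assume $\E X=0$ and $\Sigma=I$.

Fix a unit vector $u$.
By~\eqref{Eq:KLS}, $|\E[\ip uX\phi(X)]|\le\beta^{-1/2}(\E|\nabla\phi(X)|^2)^{1/2}$ for every smooth Lipschitz $\phi$.
The Riesz representation theorem gives a vector field $w$ such that
\[
\E\ip{w(X)}{\nabla\phi(X)}=\beta\,\E[\ip uX\phi(X)]\ \text{ for all such }\phi,\qquad\E|w(X)|^2\le\beta .
\]
Taking $\phi(x)=\ip ux$ shows that $\E\ip{w(X)}u=\beta$. Hence $\E|u-w(X)|^2\le1-\beta$.

Now write $u=w(X)+(u-w(X))$.
We integrate by parts in $X$ for the first term and in $W$ for the second. For every test function $\phi$,
\[
\E\ip u{\nabla\phi(X+W)}=\E\Big[\phi(X+W)\Big(\beta\ip uX+\ip{u-w(X)}{s_W}\Big)\Big].
\]
Thus $\ip u{s_{X+W}}$ is the conditional expectation of $\beta\ip uX+\ip{u-w(X)}{s_W}$ given $X+W$.
The two summands are orthogonal, because $s_W$ is centered and independent of $X$.
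So $\E\ip u{s_{X+W}}^2\le\beta^2+(1-\beta)a$, which is~\eqref{Eq:FisherStep}.

We return to $P$-coordinates.
Strong convexity of $F$ gives $\Sigma\preceq\sigma^2I$, so $\J(2qG)=I/(4q^2)\preceq\Lambda^2n\,\Sigma^{-1}$.
Adding $X_1,\dots,X_q$ one at a time and using~\eqref{Eq:FisherStep},
\[
\J(2qY)\preceq\big(\beta+(1-\beta)^q\Lambda^2n\big)\Sigma^{-1}\preceq2\Sigma^{-1}
\]
by the choice of $q$. The lemma follows since $\J(Y)=4q^2\J(2qY)$.
\end{proof}

\subsubsection{Proof of Lemma~\ref{Lem:Flat}}

\begin{proof}
Since $\nabla\Psi$ is Lipschitz, integration by parts gives $B=\E[\nabla\Psi(Y)\,s_Y^\top]$.
By Cauchy-Schwarz and Lemma~\ref{Lem:Fisher}, the $i$-th row of $B\Sigma^{1/2}$ has squared length at most $8q^2\,\E[\partial_i\Psi(Y)^2]$.
Also $|\nabla\Psi|^2\le2\Psi$, because $\nabla\Psi(y)=y-\Pi(y)$.
Summing over the rows and using~\eqref{Eq:PsiBound},
\[
\E|B(X-\E X)|^2=\Tr(B\Sigma B)\le16q^2\,\E\,\Psi(Y)\le24q^2n .
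\]

For~\eqref{Eq:Flat2} we may assume $\|u\|_F=1$, so that $\Psi(\pm u)\le\hat F(\pm u)\le n$.
Using convexity twice,
\[
\pm\ip{\nabla\Psi(y)}u\le\Psi(\pm u)-\Psi(y)+\ip{\nabla\Psi(y)}y\le n+\Psi(2y).
\]
By~\eqref{Eq:PsiBound}, the variable $\ip{\nabla\Psi(Y)}u$ has $L^2$ norm at most $6n$.
Since $0\preceq B\preceq I$,
\[
|Bu|^2\le\ip u{Bu}=\E\big[\ip{\nabla\Psi(Y)}u\ip{s_Y}u\big]\le6n\cdot\sqrt8\,q\,|u|_{\Sigma^{-1}}.\qedhere
\]
\end{proof}

\subsubsection{Proof of Lemma~\ref{Lem:Contract}}
\label{Pf:Contract}

\begin{proof}
Write $R=R(P)$ and $Q(x)=|x|^2/(2\sigma^2)$, so that $\rho\propto e^{-Q}\nu$. Let
\[
k=\min\{n,R^2/\sigma^2\}\ge1,\qquad t=\sigma\sqrt k/R\le1 .
\]
Let $(X,V)$ be the optimal coupling of $\rho$ and $\nu$, and let $Z=(1-t)X+tV$ have law $\rho_t$.

\emph{Step 1: $Z$ is close to a sample from $\rho$.}
We have $|x|^2/\sigma^2\le\ip x{\nabla F(x)}$, so $\E|X|^2\le n\sigma^2$ by Lemma~\ref{Lem:Moments}.
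We also have $\E|X|^2\le R^2$, since $e^{-Q}$ is decreasing in $|x|$.
Thus $\E|X|^2\le\sigma^2k$, while $\E|tV|^2=\sigma^2k$. It follows that $\E Q(Z)\le2k$.

For any distribution $\pi$ we have $H_\rho(\pi)=H_\nu(\pi)+\E_\pi Q+\log\E_\nu e^{-Q}$.
Subtract the case $\pi=\rho$ from the case $\pi=\rho_t$, and use~\eqref{Eq:McCann}:
\[
H_\rho(\rho_t)\le\E Q(Z)-\E Q(X)\le2k .
\]
By~\eqref{Eq:W1} and $\beta^{-1/2}\le q$, we can extend the coupling by a variable $X'\sim\rho$ with
\[
\E|Z-X'|_{\Sigma^{-1}}\le4qk .
\]
Convexity of $f$ and Lemma~\ref{Lem:Moments} give $\E f(Z)\le n$, so $\E F(Z)\le n+2k\le3n$.
Since $\hat F(Z-X')\le F(Z)+F(X')$, the bound~\eqref{Eq:Norm} gives $\E\|Z-X'\|_F\le5$.

\emph{Step 2: $B$ is small on $\nu$.}
By~\eqref{Eq:Flat2} and Cauchy-Schwarz,
\[
\E|B(Z-X')|\le\sqrt{17qn\cdot5\cdot4qk}\le19q\sqrt{nk}.
\]
Take $(X,V,X')$ independent of $(X_0,\hat D)$.
By~\eqref{Eq:Flat1}, each of $\E|B(X'-X_0)|$ and $\E|B(X-X_0)|$ is at most $10q\sqrt n$.
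The identity
\[
t(V-X_0)=(Z-X')+(X'-X_0)-(1-t)(X-X_0)
\]
then gives
\[
\E|B(V-X_0)|\le\frac{39q\sqrt{nk}}t=\frac{39R}\Lambda .
\]

\emph{Step 3: the new radius.}
By~\eqref{Eq:Update}, for every vector $w$,
\[
|w|_{P'^{-1}}\le|w|,\qquad|\hat Dw|_{P'^{-1}}\le|w|/\Lambda,\qquad|X_0|_{P'^{-1}}\le1 .
\]
Let $w=V-X_0$, and write $V=X_0+Bw+(D-\hat D)w+\hat Dw$. On the event $\mathcal E$,
\[
|V|_{P'^{-1}}\le1+|Bw|+2|w|/\Lambda .
\]
Here $\E|w|\le2R$, and $1\le R/\Lambda$ because $R\ge\sigma\ge\Lambda$.
Apply~\eqref{Eq:Borell} conditionally on $P'$ to conclude that
\[
\E[R(P')\mathbf 1_{\mathcal E}]\le C_0\,(1+39+4)\,\frac R\Lambda=\frac R2 .\qedhere
\]
\end{proof}

\subsubsection{Proof of Theorem~\ref{Thm:Round}}
\label{Pf:Round}

\begin{proof}
Call a round \emph{good} if $\|\hat D-D\|_\op\le1/(\Lambda T)$ and $F(X_0)\le2n+2\log(3T/\delta)$.
We use $CT^3$ probes per round, and compute each Jacobian to within $1/(2\Lambda T)$ in operator norm.
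The exact Jacobians are independent and lie between $0$ and $I$.
By the matrix Hoeffding inequality~\cite{Tro12}, the first condition fails with probability at most $\delta/(3T)$.
By Lemma~\ref{Lem:Moments} and Markov's inequality, so does the second.
Hence all rounds are good with probability at least $1-2\delta/3$.

Initially $\nabla^2F\preceq2I$, so $\ell(P_0)\le2$ by~\eqref{Eq:Norm}.
In a good round, Lemma~\ref{Lem:Inner} gives $\ell(P_{j+1})\le(1+1/T)\ell(P_j)+CT$.
So $\ell(P_j)\le CT^2$ as long as the rounds are good, and Lemma~\ref{Lem:Ball} gives the first claim.

Let $I_j$ be the indicator that the first $j$ rounds are good and $R(P_j)>\sigma$.
The radius never increases, so $I_{j+1}\le I_j$.
Lemma~\ref{Lem:Contract} gives $\E[R(P_{j+1})I_{j+1}]\le\frac12\E[R(P_j)I_j]$.
By Lemma~\ref{Lem:Moments}, $R(P_0)^2\le n\kappa$.
Therefore $\Pr(I_T=1)\le2^{-T}\sqrt{n\kappa}\le\delta/3$, which gives the second claim.

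The number of samples is $O(T\cdot T^3\cdot q)=O(T^6)$. We now count queries.
The set $\{f\le n\}$ lies in a ball of radius $\sqrt{2n\kappa}$, so the first claim implies $I\preceq P_j\preceq(2n\kappa/r^2)I$.
We halt if this bound is violated, which can only happen after a bad round.
Thus in $P_j$-coordinates, $\nabla^2F\succeq\sigma^{-2}I$, and the norm and Lipschitz constant of $\nabla^2F$ are $e^{O(T)}$.

Given a probe $y$, the pair $(x,x')$ in~\eqref{Eq:Jac} has norm at most $\sigma|y|$.
Cutting planes in $\R^{2n}$ locate it to within $e^{-CT}$ using $O(n(T+\log(1+|y|)))$ queries.
Differences of gradients with step $e^{-CT}$ then give both Hessians using $2n+2$ queries.
For $C$ large, this determines~\eqref{Eq:Jac} to the required accuracy.
Finally, $\E\log(1+|Y|)=O(T)$, and there are $O(T^4)$ probes in all.
\end{proof}

\subsection{Proofs for \S\ref{Sec:Billiard}: Billiard dynamics}
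\label{Pf:Billiard}

Let $\tilde\mu\propto e^{-Nh}\mathbf 1_\Omega$, so that $\mu\propto e^{-h^2/2}\tilde\mu$.
Under $\tilde\mu$ we have $x\sim\rho$, and $Nh-F(x)$ is an independent standard exponential variable.
By Lemma~\ref{Lem:Moments}, $\E_{\tilde\mu}e^{Nh/2}\le2^{n+1}$.
Since $h\ge0$ and $e^{-h^2/2}$ is decreasing, this gives
\begin{equation}\label{Eq:Height}
\tilde\mu(h>1)\le\delta,\qquad\E_\mu e^{Nh/2}\le2^{n+1},\qquad\E_\mu e^{h^2/2}=\frac1{\E_{\tilde\mu}e^{-h^2/2}}\le4 .
\end{equation}

\subsubsection{Proof of Lemma~\ref{Lem:Lift}}

\begin{proof}
The $x$-marginal of $\mu$ is proportional to
\[
e^{-F(x)}\int_0^\infty e^{-Ns-(s+F(x)/N)^2/2}\,ds .
\]
The integrand is jointly logconcave in $(x,s)$, so the integral is logconcave in $x$ by Pr\'ekopa's theorem.
Hence the marginal is $\sigma^{-2}$-strongly logconcave.
For $1$-Lipschitz $g$, the variable $g(x,0)$ is therefore sub-Gaussian about its mean with parameter $\sigma$.
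Also $|g(x,h)-g(x,0)|\le h$, which is sub-Gaussian with parameter $O(1)$ by~\eqref{Eq:Height}.
So the logconcave distribution $\mu$ has Gaussian concentration with parameter $O(\sigma)$, and the theorem of~\cite{Mil10} gives LSI.
\end{proof}

\subsubsection{Proofs of Lemmas~\ref{Lem:Invariant} and~\ref{Lem:Collisions}}

Along a flight, the gap $p(t)=Nh_t-F(x_t)$ satisfies
\begin{equation}\label{Eq:Gap}
p''(t)=-N(N+h_t)-\ip{\dot x_t}{\nabla^2F(x_t)\dot x_t}\le-1\qquad\text{while }h_t\ge-1 .
\end{equation}
So every flight meets $\partial\Omega$ transversally after a finite time, both forward and backward.
Let $t_i$ be the collision times and $\xi_i$ the corresponding Rayleigh variables.

Let $x_*$ be the center of a unit ball in $\{F\le n\}$, and let $z_*=(x_*,2)$.
The unit ball around $z_*$ lies in $\overline\Omega$, so $\ip{z_*-z}e\ge1$ at every boundary point.
Consider $m_t=\ip{z_*-z_t}{v_t}$.
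At the $i$-th collision the velocity gains at least $\xi_i$ in the direction $e$, so $m_t$ increases by at least $\xi_i$.
During a flight, convexity of $U$ and $U\ge0$ on $\Omega$ give
\[
\dot m_t=-|v_t|^2-\ip{z_*-z_t}{\nabla U(z_t)}\ge-|v_t|^2-U(z_*)\ge-|v_t|^2-3N .
\]
This yields the virial inequality
\begin{equation}\label{Eq:Virial}
\sum_{s<t_i\le t}\xi_i\le m_t-m_s+\int_s^t\big(|v_u|^2+3N\big)\,du .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{Lem:Invariant}]
Suppose $t_i\uparrow t_\infty<\infty$.
The energy $\frac12|v|^2+U(z)$ is constant in flight and grows by at most $\xi_i^2/2$ at the $i$-th collision.
By the law of large numbers, $|v_t|^2\le3k$ for all $t\le t_k$ once $k$ is large.
Fix $j$ with $t_\infty-t_j\le1/10$.
Then $m_{t_k}\le O(\sqrt k)+3k/10$, and~\eqref{Eq:Virial} gives $\sum_{j<i\le k}\xi_i\le6k/10+O(\sqrt k)$ as $k\to\infty$.
This has probability zero, since $\E\xi_i=\sqrt{\pi/2}>1$.

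For stationarity, consider the finite flux measure $|\ip ve|\,e^{-U(z)-|v|^2/2}\,dS(z)\,dv$ on boundary states.
Let $\mathsf m_+$ and $\mathsf m_-$ be its restrictions to $\ip ve>0$ and $\ip ve<0$.
By Liouville's theorem and conservation of energy, a flight carries $\mathsf m_+$ to $\mathsf m_-$.
The collision rule carries $\mathsf m_-$ to $\mathsf m_+$, because under either measure the normal speed is Rayleigh and independent of the other coordinates.
So the chain of post-collision states preserves $\mathsf m_+$.

Start the process $\omega_s=(z_s,v_s)$ from $\mathsf m_+$, and let $t_1$ be its first collision time.
Liouville's theorem also shows that $\E_\Gamma g$ is a fixed multiple of $\E_{\mathsf m_+}\int_0^{t_1}g(\omega_s)\,ds$ for bounded $g$.
Evolving $\Gamma$ for time $t$ replaces the interval $[0,t_1]$ by $[t,t_1+t]$.
This does not change the value, since the integrals over $[0,t]$ and $[t_1,t_1+t]$ have the same expectation.
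\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem:Collisions}]
By Lemma~\ref{Lem:Invariant}, the law of $(z_t,v_t)$ is at most $A\Gamma$ at all times.
Jensen's inequality then gives $\E\,g(z_t,v_t)\le\log A+\log\E_\Gamma e^g$ for any $g$.
We apply this with $g=|v|^2/4$, $Nh/2$ and $h^2/2$.
Using~\eqref{Eq:Height} and the bound $|x|^2\le2\sigma^2Nh$ on $\Omega$, we get
\[
\E|v_t|^2\le C(N+\log A),\qquad\E|z_t-z_*|^2\le C\sigma^2(N+\log A).
\]
Now take expectations in~\eqref{Eq:Virial} with $s=0$ and $t=\tau$.
Since $\E m_0=0$ and $\E\tau=O(\sigma)$, the right side is $O(\sigma(N+\log A))$.
Each $\xi_i$ is independent of the event $\{t_i\le\tau\}$, so the left side is $\sqrt{\pi/2}$ times the expected number of collisions.
\end{proof}

\subsubsection{Proof of Lemma~\ref{Lem:KL}}

\begin{proof}
The law of $(z_t,v_t)$ is at most $A\Gamma$ for all $t$.
In particular $\mu_+\le A\mu$, and all moments are bounded uniformly in time.
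Write $(z,v)=(z_\tau,v_\tau)$.
Let $\pi$ be the law of $(\tau,z)$, and let $\pi_*=\mathrm{Exp}(\lambda)\otimes\mu$. Define
\[
a=H_{\pi_*}(\pi),\qquad b=\E\,H_{\N(0,I)}\big(\mathrm{Law}(v\mid\tau,z)\big).
\]
The chain rule, data processing and the stationarity of $\Gamma$ give
\[
H_\mu(\mu_+)\le a,\qquad a+b\le H_\mu(\mu_0).
\]
So it is enough to show that $a\le8b$.

\emph{Step 1: an inequality for convex test functions.}
Let $\mathcal T=[0,\infty)\times\overline\Omega$.
Let $\phi$ be a smooth convex function on $\R^{n+2}$ with bounded first and second derivatives, whose gradient takes values in $\mathcal T$.
Write $\nabla\phi(t,z_t)=(s_t,y_t)$ and $w_t=(1,v_t)$, and define
\[
\chi_t=s_t-t+\ip{y_t-z_t}{v_t}.
\]
At a collision, $v_t$ changes by a positive multiple of $e$, and $\ip{y_t-z_t}e\ge0$ because $\Omega$ is convex.
So $\chi_t$ can only jump upward. During a flight,
\begin{align*}
\dot\chi_t&=\ip{w_t}{\nabla^2\phi\;w_t}-1-|v_t|^2-\ip{y_t-z_t}{\nabla U(z_t)}\\
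&\ge\ip{w_t}{\nabla^2\phi\;w_t}-1-|v_t|^2+U(z_t)-U(y_t).
\end{align*}
Also $\E\chi_0=\E s_0\ge0$, since $v_0$ is centered and independent of $z_0$.
For an independent exponential time we have $\E\int_0^\tau g_t\,dt=\lambda^{-1}\E g_\tau$.
Integrating up to $\tau$, and dropping the subscript $\tau$, we obtain
\begin{equation}\label{Eq:Test}
\E\big[\ip w{\nabla^2\phi\;w}-1-|v|^2+U(z)-U(y)\big]\le\lambda\,\E\big[s-\tau+\ip{y-z}v\big].
\end{equation}

\emph{Step 2: passing to the optimal map.}
Let $\phi$ now be the convex potential of the optimal transport map from $\pi$ to $\pi_*$.
Its gradient lies in $\mathcal T$ almost surely and belongs to $L^2(\pi)$.
We claim that~\eqref{Eq:Test} still holds, with $\nabla^2\phi$ the almost everywhere defined Alexandrov Hessian.

Let $\phi^*$ be the convex conjugate of $\phi$. For large $j$, define
\[
\phi_j(\cdot)=\sup\big\{\ip\theta{\cdot}-\phi^*(\theta):\theta\in\mathcal T,\ |\theta|\le j\big\}.
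\]
This function is convex and $j$-Lipschitz, with gradient in the convex set $\mathcal T$.
So Step 1 applies to its mollifications, whose gradients and Hessians converge almost everywhere to those of $\phi_j$.
Moreover, $\phi_j$ and $\phi$ have the same value, gradient and Hessian $\pi$-almost everywhere on $\{|\nabla\phi|\le j\}$, and so $|\nabla\phi_j|\le|\nabla\phi|$ almost surely.
We first remove the mollification and then let $j\to\infty$.
In both limits, Fatou's lemma handles the nonnegative Hessian term and dominated convergence handles the other terms.
This proves the claim.

\emph{Step 3: the left side of~\eqref{Eq:Test}.}
Let $\bar v$ and $S$ be the mean and covariance of $v$ given $(\tau,z)$.
The Gaussian maximizes entropy for a given covariance, so
\begin{equation}\label{Eq:MaxEnt}
\E\big[|\bar v|^2+\Tr S-(n+1)-\log\det S\big]\le2b .
\end{equation}
In particular, $\E|\bar v|^2\le2b$.
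The matrix $\E[ww^\top\mid\tau,z]$ has size $n+2$ and determinant $\det S$.
Apply $x\ge1+\log x$ to the eigenvalues of its product with $\nabla^2\phi$:
\[
\E\big[\ip w{\nabla^2\phi\;w}\mid\tau,z\big]\ge n+2+\log\det S+\log\det\nabla^2\phi .
\]
The Monge-Amp\`ere equation $\pi(\tau,z)=\pi_*(s,y)\det\nabla^2\phi$ holds almost surely~\cite{McC97}. It can be written as
\[
\log\det\nabla^2\phi+U(z)-U(y)=\log\frac{\pi(\tau,z)}{\pi_*(\tau,z)}+\lambda(s-\tau).
\]
The variables $s$ and $\tau$ have the same law, so this expression has mean $a$.
Together with~\eqref{Eq:MaxEnt}, this shows that the left side of~\eqref{Eq:Test} is at least $a-2b$.

\emph{Step 4: the right side of~\eqref{Eq:Test}.}
One coupling of $\pi$ and $\pi_*$ keeps $\tau$ fixed and moves $z$ optimally.
By Lemma~\ref{Lem:Lift} and Talagrand's inequality, its cost is at most $2a/\lambda^2$.
Hence $\E|y-z|^2\le W_2(\pi,\pi_*)^2\le2a/\lambda^2$.
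The right side of~\eqref{Eq:Test} equals $\lambda\,\E\ip{y-z}{\bar v}$, which is at most $2\sqrt{ab}$.

We conclude that $a-2b\le2\sqrt{ab}\le a/2+2b$, that is, $a\le8b$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{Thm:Billiard}}

\begin{proof}
It suffices to achieve error $O(\delta)$.

\emph{The exact chain.}
Start from the uniform distribution on $[-(nL)^{-1/2},(nL)^{-1/2}]^n\times[1,2]$.
This box lies in $\Omega$, and $U\le3N$ on it.
The normalizing constant of $\mu$ is at most $(2\pi\sigma^2)^{n/2}$.
So the initial law is at most $A\mu$, with $\log A\le3N+\frac n2\log(2nL\sigma^2)$.

By Lemma~\ref{Lem:KL} and Pinsker's inequality, the chain is within $\delta$ of $\mu$ after $O(\log(\delta^{-1}\log A))$ steps.
Rejection with $g=h^2/2$, as in Section~\ref{Sec:Tools}, then yields a point whose $x$-coordinate is within $O(\delta)$ of $\rho$, by~\eqref{Eq:Height}.
It needs $O(1)$ independent runs in expectation.

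Call a collision or the start of a step an \emph{event}.
By Lemma~\ref{Lem:Collisions}, the expected number of events in a run is at most some $E=O(n\sigma\log^C(nL\sigma/\delta))$.

\emph{Simulation by queries.}
A normal vector costs one query, so only the collision times need to be approximated.
Let $K=\lceil E/\delta\rceil$ and $\zeta=(\delta/(nL\sigma))^{C}$ with $C$ large.
With probability $1-O(\delta)$, the exact run has the following properties.
\begin{enumerate}
\item It has at most $K$ events. This follows from Markov's inequality.
\item We have $|z_t|+|v_t|\le1/\zeta$ throughout. Indeed, the energy bounds both terms, and it grows only through the Gaussian and Rayleigh draws.
\item We have $|p'|\ge\zeta$ just after each event. Indeed, $p'$ is then $|(-\nabla F,N)|\ge1$ times a fresh standard Gaussian or Rayleigh variable.
\item No exponential clock rings within time $\zeta$ of the moment at which the current flight would hit $\partial\Omega$. By memorylessness, this fails with probability $O(\zeta)$ per flight.
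\end{enumerate}
By~\eqref{Eq:Gap} and property 2, we have $-\zeta^{-3}\le p''\le-1$ on each flight, continued until the explicit time at which $h=-1$.
A flight begins with $p\ge0$ and $|p'|\ge\zeta$.
If it begins with $p'>0$, then $p$ rises to at least $\zeta^5/2$.
In either case, $p'\le-\zeta^3$ at the last zero of $p$, which is the collision time.

By the implicit function theorem and property 4, the time and state at each event are $\zeta^{-O(1)}$-Lipschitz functions of those at the previous event, on a neighborhood of radius $\zeta^{O(1)}$.
Suppose we use the same random draws and compute each collision time to within $\zeta^{CK}$.
By induction, the simulation then has the same sequence of events as the exact run and ends within distance $\zeta$ of it.

This accuracy takes few queries, since each query gives $p$ and $p'$ at one time.
By concavity, a time lies before the last zero exactly when $p>0$ or $p'>0$ there.
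Bisection therefore finds that zero to within $\zeta^{C}$ in $O(\log(1/\zeta))$ queries.
From there Newton's method converges quadratically, and reaches accuracy $\zeta^{CK}$ in $O(\log K)$ more queries.
We stop a run after $K$ events, so the expected number of simulated events is at most $E+O(\delta)K=O(E)$.

The acceptance probability is Lipschitz in $h$, so the two runs make the same decision except with probability $O(\zeta)$.
Finally, we add $\sqrt\zeta\,G$ to the output.
This turns a displacement of $\zeta$ into a total variation error of at most $\sqrt\zeta$.
It also moves $\rho$ by at most $\sqrt{nL\zeta}$, since translating $\rho$ by $u$ costs at most $L|u|^2/2$ in KL divergence.
Both errors are $O(\delta)$.
\end{proof}

\subsection{Proofs of the main results}

\subsubsection{Proof of Theorem~\ref{Thm:Main}}
\label{Pf:Main}

\begin{proof}
\emph{Normal form.}
Rescale so that $R=1$, and let $\alpha=\eps/4$ and $f_1=f+\frac\alpha2|x|^2$.
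Replacing $f$ by $f_1$ moves $\nu$ by at most $\eps/8$ and does not increase its second moment.
By Lemma~\ref{Lem:Moments}, the mean squared distance to the minimizer of $f_1$ is at most $n/\alpha$.
So the minimizer has norm at most $1+\sqrt{n/\alpha}$.

Cutting planes find a point $x_0$ with $|\nabla f_1(x_0)|\le\eps\sqrt\alpha/8$ in $O(n\log\Xi)$ queries.
Subtracting the linear function $\ip{\nabla f_1(x_0)}x$ makes $x_0$ the exact minimizer.
By strong logconcavity, this costs at most $|\nabla f_1(x_0)|^2/(2\alpha)$ in KL divergence, and so at most $\eps/8$ in total variation.
We now translate $x_0$ to the origin, subtract a constant, and rescale by $\sqrt{L+1}$.
Assumption~\ref{As:Normal} then holds with $\kappa=O(\Xi)$, and the total error so far is at most $\eps/4$.

\emph{Preconditioning.}
Let $\delta=\Xi^{-C}$ with $C$ large, and run Theorem~\ref{Thm:Round}. Here $T=O(\log\Xi)$.
Each sample is produced by Theorem~\ref{Thm:Billiard} with error $\delta$, in $P_j$-coordinates dilated by $1/r$.
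As long as the earlier rounds are good, that theorem applies with $\sigma/r=O(\sqrt n\log^4\Xi)$ in place of $\sigma$ and with $L=\Xi^{O(1)}$.
So a sample costs $O(n^{3/2}\log^C\Xi)$ queries in expectation.

We couple these samples with exact ones.
Say that the run \emph{fails} if a coupling fails, a round is bad, or $R(P_T)>\sigma$.
This has probability $O(T^6\delta)\le\eps/4$.

\emph{The final sample.}
In $P_T$-coordinates, $\E_\nu|x|^2\le\sigma^2$.
By~\eqref{Eq:Borell}, $\nu(|x|>b)\le\delta$ for $b=C_0\sigma\log(1/\delta)$.
The potential $f+|x|^2/(2b^2)$ is at most $F_{P_T}$, so its level set at height $n$ contains a ball of radius $r$.
We sample from it by Theorem~\ref{Thm:Billiard}, and apply rejection with $g=|x|^2/(2b^2)$.
This costs $O(n^{3/2}\log^C\Xi)$ expected queries and has error $O(\delta)\le\eps/4$.

Let $S=O(n^{3/2}\log^C\Xi)$ bound the expected number of queries made before any failure.
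We stop the algorithm after $4S/\eps$ queries.
This adds at most $\eps/4$ to the error, and makes the expected number of queries at most $2S$.

\emph{Function values only.}
A forward difference with step $\eta$ approximates a gradient to within $\sqrt n\,L\eta$ from $n+1$ values of $f$, and $\eta$ may be as small as we like.
The oracle is used only in cutting planes, differences of gradients, normal vectors and root finding.
Each of these is needed to a positive accuracy known in advance, and tolerates sufficiently small oracle errors.
So the count is multiplied by $n+1$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{Thm:LSI}}

\begin{proof}
We run the proximal sampler~\cite{LST21} with step size $\eta=1/(\alpha+\gamma)$.
From $x_k\sim\rho_k$, it draws $y_k\sim\N(x_k,\eta I)$, and then draws $x_{k+1}$ from the distribution with potential
\[
f_k(x)=f(x)+\frac{|x-y_k|^2}{2\eta}.
\]
Under LSI, $H_\nu(\rho_k)\le(1+\alpha\eta)^{-2k}H_0$~\cite[Theorem 3]{CCSW22}.
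So $k_0=O((1+\gamma/\alpha)\log(2+H_0/\eps^2))$ exact steps give total variation error $\eps/3$.

The function $f_k$ is $\alpha$-strongly convex, and it is $(3L,M)$-smooth because $\alpha,\gamma\le L$.
Its minimizer is within $|\nabla f(y_k)|/\alpha$ of $y_k$.
So the second moment of $x_{k+1}$ about $y_k$ is at most
\[
R_k^2=\frac{2|\nabla f(y_k)|^2}{\alpha^2}+\frac{2n}\alpha,
\]
which we compute with one query.

By~\cite[Section 8.2.1]{VW19}, $\E_{\rho_k}|\nabla f|^2\le4L^2H_0/\alpha+2nL$.
Also $\E|\nabla f(y_k)-\nabla f(x_k)|^2\le nL^2/\alpha$.
By Markov's inequality, with probability $1-\eps/3$ all the numbers $\alpha R_k^2$, $k<k_0$, are below a fixed polynomial in $n$, $L/\alpha$, $H_0$ and $1/\eps$.
We stop if this bound fails.
Otherwise we implement each step by Theorem~\ref{Thm:Main}, with error $\eps/(3k_0)$.
\end{proof}

\section{Discussion}
\label{Sec:Disc}

We have shown that a smooth logconcave distribution in arbitrary position can be sampled with $\tilde O(n^{3/2})$ first-order queries, with polylogarithmic dependence on every other parameter.
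This gives the kind of sampler envisaged in~\cite{VW19}.
The invariance comes from the preconditioning rounds, which never estimate the covariance of the target.

We do not know whether the exponent $3/2$ is optimal, or whether sampling can match the $\tilde O(n)$ queries of convex optimization.
Apart from its samples, our preconditioner already costs only $\tilde O(n)$ queries.
The extra factor comes from $\sigma\approx\sqrt n$.
The envelope $\Psi$ is of order $n$ at the probe, so the analysis can miss a single direction whose variance is below $n$.

The Lipschitz constant of the Hessian is used only to evaluate~\eqref{Eq:Jac} at an approximate minimizer.
Because of that step, Theorem~\ref{Thm:Main} does not cover convex bodies given by a membership oracle.
Extending the method to them would require a cheap estimate of the average Jacobian of a nonsmooth proximal map.

Finally, our bounds count queries in exact arithmetic.
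The billiard is simulated to very high precision, and we have made no attempt to reduce the logarithmic factors.
A version that works at low precision would be of practical interest.

\end{document}
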